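\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{Weak Turbulence in Incompressible Elastodynamics in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equilibrium of incompressible Hookean elastodynamics is unstable on the two-dimensional torus. For every $s>1$ there are smooth solutions, initially arbitrarily small in $H^s$, which move almost all of their energy to an arbitrarily high frequency and become arbitrarily large in $H^s$. The equilibrium is unstable even in the $C^\infty$ topology.
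\end{abstract}

\section{Introduction}

This paper studies small solutions of incompressible Hookean elastodynamics whose displacement is periodic in space. The equilibrium minimizes the energy. The linearized system is the wave equation, which preserves every Sobolev norm. The nonlinearity is so degenerate that plane shear waves of any shape and size are exact solutions. We show that the equilibrium is nevertheless unstable in every Sobolev norm stronger than the energy norm.

Let us first recall the theory in the whole space. After the work of Klainerman \cite{Kl} and Christodoulou \cite{Ch} on the null condition, global existence of small elastic waves in three dimensions was proved by Sideris \cite{Si} and Agemi \cite{Ag} for compressible materials satisfying that condition, and by Ebin \cite{Eb} and Sideris and Thomases \cite{ST} for incompressible ones. In two dimensions, Lei, Sideris and Zhou \cite{LSZ} obtained almost global existence. Lei \cite{Lei} then found a strong null condition in the Hookean system and proved global existence; see also Wang \cite{Wa}. Cai \cite{Cai} showed that the highest order energy of these solutions stays bounded. Zhang and Zhou \cite{ZZ} used a wave map structure to obtain global solutions for data which are small in a critical Besov space, without weights.

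All these results combine the null structure with dispersion. It is natural to ask how much stability is due to the structure alone, and the torus, where waves do not decay, is the place to test this. There one meets the problem of the transfer of energy to high frequencies, emphasized by Bourgain \cite{Bo}. For the cubic Schr\"odinger equation on $\T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed, for each $s>1$, solutions which start arbitrarily small in $H^s$ and become arbitrarily large in $H^s$. Guardia and Kaloshin \cite{GK} estimated the time needed. Related results are due to G\'erard and Grellier \cite{GG} for the half-wave equation and to Maspero and Murgante \cite{MM} for a quasilinear fractional Schr\"odinger equation on the circle. We are not aware of a result of this kind in elastodynamics.

We prove three theorems, which are stated in Section \ref{Eq}.
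\begin{itemize}
\item The analogue of the theorem of \cite{CKSTT} holds for every $s>1$. Moreover, all but an arbitrarily small fraction of the energy passes from one Fourier mode to another of arbitrarily larger frequency.
\item There is a fixed Sobolev norm which becomes arbitrarily large for data arbitrarily small in $C^\infty$. This does not follow from the first statement, in which the data are large in the norms above $H^s$.
\item Every finite system of three-wave interactions among the harmonics of a plane wave, with arbitrarily prescribed real coupling constants, is realized by small solutions.
\end{itemize}

The main observation is that the degeneracy of the system can be used to control it. A plane wave does not interact with itself, so its profile is moved only by the waves which cross it. We add finitely many weak auxiliary waves. Each of them contributes an explicit term to an averaged Hamiltonian for the profile. These terms are linearly independent rational functions of the auxiliary wave vector, and they are odd. Hence we can choose the auxiliary waves so as to prescribe any finite part of the quadratic and cubic Hamiltonian. For the first theorem we prescribe a dyadic model of the type studied by Katz and Pavlovi\'c \cite{KP}. The idea of programming a fluid equation so that it runs a chosen quadratic system is due to Tao \cite{T1,T2}, who varies the nonlinearity or the underlying manifold. Here only the initial data vary. For the second theorem we prescribe a Hamiltonian whose linearized flow transports waves to high frequency, a mechanism also used in \cite{MM}.

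If $A$ is the amplitude, the transfer is a five-wave effect which takes a time of order $A^{-3}$. The usual cubic estimate allows errors to grow like $\exp(CA^2t)$, which is far too much. We exclude the harmful four-wave resonances by an arithmetic choice of the auxiliary waves, and then estimate the wave action of the error in place of its energy.

Our solutions are constructed on long but finite time intervals. We do not obtain a single unbounded orbit or a singularity, and we do not decide whether large smooth solutions on $\R^2$ are global.

In Section \ref{Eq} we reduce the system to a scalar equation and state the results. Section \ref{Pre} contains the arithmetic and algebraic lemmas. We compute the resonant system in Section \ref{Res} and construct approximate solutions in Section \ref{App}. Section \ref{Err} contains the estimate of the error, and Section \ref{Inst} the proof of instability in $C^\infty$.

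\section{Equation and Its Basic Properties}\label{Eq}

Let $\T^2=\R^2/2\pi\Z^2$, with measure normalized to have mass one. We write the flow map as $X(t,y)=y+Y(t,y)$, where $Y$ is periodic with mean zero, and put $\Box=\partial_t^2-\Delta$ and $D=(\partial_t,\nabla)$. The system of incompressible Hookean elastodynamics in Lagrangian coordinates is
\begin{equation}\label{E}
\Box Y=-(\nabla X)^{-\top}\nabla p,\qquad \nabla\cdot Y=-\det\nabla Y,
\end{equation}
with a periodic pressure $p$. The energy $\frac12\|DY\|_{L^2}^2$ is conserved. For functions of mean zero we use the norm $\|f\|_{H^s}=\||\nabla|^sf\|_{L^2}$.

We first eliminate the constraint; compare \cite{ZZ}. Let $\nabla^\perp=(-\partial_2,\partial_1)$, $R=\nabla^\perp|\nabla|^{-1}$, and
\[
B(Y,W)=\nabla\Delta^{-1}\nabla\cdot\big(W^2\nabla^\perp Y^1-W^1\nabla^\perp Y^2\big).
\]
The form $B$ is symmetric. Its symbol at frequencies $k,k'$ is bounded by a multiple of $|k\wedge k'|/|k+k'|\le\min(|k|,|k'|)$. Thus $B$ maps $H^s\times H^s$ to $H^s$ for $s>2$, and $B(Y,\cdot)$ has order zero when $Y$ is smooth. With the scalar unknown $\phi=R^*Y$, the constraint reads
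\[
Y+\tfrac12B(Y,Y)=R\phi ,
\]
and it determines a small $Y$ analytically in terms of a small $\phi$.

The first equation in \eqref{E} is equivalent to $R^*(\nabla X)^\top\Box Y=0$. Indeed, the latter says that $\Box Y=(\nabla X)^{-\top}(c(t)-\nabla p)$, and taking the mean gives $c=0$. Put $P=(I+B(Y,\cdot))^{-1}$, so that $DY=PRD\phi$. Applying $\Box$ to the constraint, we obtain
\begin{equation}\label{S}
\begin{split}
\Box\phi=\cN:={}&\big[R^*(\nabla X)^\top PR\big]^{-1}R^*(\nabla X)^\top P\\
&\times\Big(B(\partial_tY,\partial_tY)-\sum_jB(\partial_jY,\partial_jY)\Big).
\end{split}
\end{equation}
For the complex unknown $a=|\nabla|^{1/2}\phi+\ii|\nabla|^{-1/2}\partial_t\phi$ this becomes
\begin{equation}\label{A}
\partial_ta=\cF(a):=-\ii|\nabla|a+\ii|\nabla|^{-1/2}\cN .
\end{equation}
We shall use the following properties.

\medskip
(P1) The nonlinear part of $\cF$ is a real analytic map near zero in $H^3$, and it vanishes to second order. So \eqref{A} is locally well posed there. By commuting with $\nabla$, smooth solutions stay smooth while they are small in $H^3$. If $a$ is small in $H^{10}$, the derivative of the nonlinear part at $a$ is bounded on $H^j$ for $0\le j\le3$, and depends analytically on $a$. This follows from \eqref{S} and the bounds for $B$.

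(P2) If $\phi$ depends on $y$ only through one linear function $k\cdot y$, then $Y=R\phi$ and $\cN=0$.

(P3) The multilinear terms of $\cN$ have polynomially bounded symbols. The symbols are real, because \eqref{S} is a real equation which is invariant under $\phi(t,y)\mapsto\phi(-t,-y)$.

(P4) Solutions of \eqref{S} satisfy the Euler--Lagrange equation of the action $\frac12\iint(|\partial_tY|^2-|\nabla Y|^2)$, regarded as a functional of $\phi$. Hence the flow preserves the two-form
\[
\sigma_a(w,w')=\int\big(\delta Y\cdot\delta'\partial_tY-\delta\partial_tY\cdot\delta'Y\big)\,dy ,
\]
where $\delta,\delta'$ are the variations at $a$ in the directions $w,w'$. As a form on $L^2$ it depends smoothly on small $a\in H^{10}$, and $\sigma_0(w,w')=\operatorname{Im}\int\bar ww'$.

\medskip
We now state the main results.

\begin{thm}\label{T1}
Let $s>1$, $0<\delta<1$ and $J\in\mathbb N$. There are $N\in\mathbb N$, $T>0$ and a smooth solution of \eqref{E} on $[0,T]\times\T^2$, with $|DY|\le\delta$ everywhere, such that
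\[
\|DY(0)\|_{H^{s-1}}\le\delta,\qquad \|DY(T)\|_{H^{s-1}}\ge\tfrac13\,2^{J(s-1)}\delta .
\]
A fraction at least $1-\delta$ of the energy is carried by the frequencies $\pm(N,0)$ at time $0$, and by the frequencies $\pm(2^JN,0)$ at time $T$.
\end{thm}

The range $s>1$ is optimal, since the energy is conserved.

\begin{thm}\label{T2}
There is an absolute constant $s_0$ with the following property. For all $s>0$ and $\delta>0$ there are $T>0$ and a smooth solution of \eqref{E} on $[0,T]\times\T^2$, with $|DY|\le\delta$ everywhere, such that
\[
\|DY(0)\|_{H^s}\le\delta,\qquad \|DY(T)\|_{H^{s_0}}\ge\delta^{-1}.
\]
\end{thm}

\begin{rem}
Planar solutions are also solutions on $\T^d$. So both theorems hold in every dimension $d\ge2$.
\end{rem}

To state the third result, fix $M\in\mathbb N$ and real numbers $c_{ln}$, for $1\le l\le n$ and $l+n\le M$. Consider the system
\begin{equation}\label{3W}
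\frac{d\Gamma_n}{d\tau}=\ii n\frac{\partial H}{\partial\bar\Gamma_n}\quad(1\le n\le M),\qquad
H=2\operatorname{Re}\sum c_{ln}\Gamma_l\Gamma_n\bar\Gamma_{l+n}.
\end{equation}
It conserves $\sum|\Gamma_n|^2$. Let $F(\tau,x)$ be the function of mean zero with $\partial_xF=2\operatorname{Re}\sum\Gamma_n(\tau)e^{\ii nx}$.

\begin{thm}\label{T3}
Let $\Gamma$ solve \eqref{3W} on $[0,\tau_0]$ with $\sum|\Gamma_n|^2=1$, and let $s,\epsilon>0$. There is $\eta>0$ such that, for all sufficiently small $A>0$, the system \eqref{E} has a smooth solution $Y$ for $0\le t\le\tau_0\eta^{-2}A^{-3}$ with
\[
\|D(Y-Y_*)(0)\|_{H^s}+\sup_t\|D(Y-Y_*)(t)\|_{H^2}\le\epsilon A,
\]
where $Y_*(t,y)=\big(0,AF(\eta^2A^3t,y_1-t)\big)$.
\end{thm}

Let us show at once that Theorem \ref{T3} implies Theorem \ref{T1}. Take $M=2^J$, let $c_{nn}=1/(2n)$ for $n=1,2,4,\dots,2^{J-1}$, and let the other constants vanish. We obtain a solution of \eqref{3W} by putting $\Gamma_{2^l}=-\ii x_l$ and all other $\Gamma_n=0$, where
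\[
x_l'=x_{l-1}^2-x_lx_{l+1}\quad(0\le l\le J),\qquad x_{-1}=x_{J+1}=0 .
\]
Start from $x=(1,0,\dots,0)$. Then $\sum x_l^2=1$, so all derivatives of $x$ are bounded. Since $x_J'=x_{J-1}^2$, the function $x_{J-1}^2$ is integrable and $x_{J-1}\to0$ as $\tau\to\infty$. If $x_l\to0$, then $x_l'\to0$, and therefore $x_{l-1}\to0$. Hence $x\to(0,\dots,0,1)$.

Apply Theorem \ref{T3} with $\tau_0$ large, $\epsilon$ small and $A=\frac13\delta N^{1-s}$, where $N$ is large. Up to an arbitrarily small multiple of $A$, the function $DY(0)$ has frequencies $\pm(1,0)$ and norm $2A$ in $H^{s-1}$. In the same sense $DY(t)$ has, at the final time, frequencies $\pm(2^J,0)$ and norm $2A$ in $L^2$. The rescaled solution $N^{-1}Y(Nt,Ny)$ has all the properties stated in Theorem \ref{T1}.

It remains to prove Theorems \ref{T3} and \ref{T2}. In both proofs $A$ is chosen last. Implicit constants may depend on all the earlier choices, but not on $A$ or $t$.

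\section{Preliminaries}\label{Pre}

Given $M$, we put $n_*=103!\,M$. This number will bound the harmonics present in the approximate solution. We begin by choosing the possible wave vectors. Let $\e_0,\e_1,\dots$ be the standard basis of the finitely supported integer sequences $m=(m_i)$. Given vectors $k_i$, write
\[
k(m)=\sum m_ik_i,\qquad \omega(m)=\sum m_i|k_i| .
\]

\begin{lem}\label{Lat}
There are vectors $k_0=(1,0),k_1,k_2,\dots$ in $\Z^2$ with the following properties.

{\rm(a)} For $i\ge1$ the numbers $|k_i|^2$ are distinct primes and $|k_i|\ge10M$. Every open sector contains infinitely many $k_i$.

{\rm(b)} Suppose that $|m_i|\le3n_*$ for all $i$, and that $k,k'\in\Z^2\setminus\{0\}$ satisfy
\begin{equation}\label{Pair}
k+k'=k(m),\qquad |k|+|k'|=\omega(m).
\end{equation}
Then either $m=n\e_i$ with $n\ge2$, and $k,k'$ are positive multiples of $k_i$; or $m=n\e_i+n'\e_{i'}$ with $i\ne i'$ and $n,n'\ge1$, and $\{k,k'\}=\{nk_i,n'k_{i'}\}$.
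\end{lem}

\begin{proof}
Let $b,b'\in\Z^2$ be independent, and let $v$ be a primitive vector parallel to $b+b'$. The reflection of $b$ in the line $\R v$ is $2(b\cdot v)|v|^{-2}v-b$. It is not in $\Z^2$ if $|v|>2|b|$ and $b\cdot v\ne0$. For a given $b$ these conditions hold for all $b'$ outside finitely many lines.

By Hecke's theorem \cite{He}, every open sector contains infinitely many $k\in\Z^2$ with $|k|^2$ prime. Passing to a smaller sector, we can also avoid finitely many given lines. We can therefore choose the $k_i$ successively so that (a) holds, and so that the above reflection is not in $\Z^2$ whenever $b=nk_i$ and $b'=n'k_{i'}$, with $i<i'$ and $1\le n,n'\le3n_*$.

Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So \eqref{Pair} implies that $m$ has one or two nonzero entries, and that these are positive. In the first case equality holds in the triangle inequality, and $k_i$ is primitive. This gives the first alternative. In the second case $|k|=n|k_i|$ and $|k'|=n'|k_{i'}|$ with $i<i'$, after exchanging $k$ and $k'$ if necessary. Then $k$ is $nk_i$ or its reflection, and the reflection has been excluded.
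\end{proof}

Next we introduce the coupling coefficients. For $k=(j,q)$ and $a\in\Z$ put
\[
k^a=(j+a,q),\qquad \nu_a=|k^a|^2,\qquad
C_{ab}=\frac{(k^0\cdot k^a)(k^a\cdot k^b)(k^b\cdot k^0)}{\nu_0\nu_a\nu_b}.
\]
For $1\le l\le n$, let $\mathcal P_{ln}$ be the set of pairs $(a,b)$ such that $(-a,a-b,b)$ is a rearrangement of $(l,n,-l-n)$. Define
\begin{equation}\label{QS}
\begin{split}
Q_n(k)&=\frac{nq^4}{\nu_0}\Big(\frac1{\nu_n}-\frac1{\nu_{-n}}\Big)=-\frac{4n^2jq^4}{\nu_0\nu_n\nu_{-n}},\\
S_{ln}(k)&=q^3\sum_{(a,b)\in\mathcal P_{ln}}\frac{C_{ab}}{ab}.
\end{split}
\end{equation}

\begin{lem}\label{Ind}
{\rm(a)} The functions $Q_n$ and $S_{ln}$ are odd in $k$ and linearly independent.

{\rm(b)} For fixed $k$ and large $n$,
\[
Q_n=\sum_{l\ge1}Q^{(l)}n^{-2l},\qquad S_{1n}=S_\infty n^{-2}+O(n^{-3}),
\]
where $Q^{(l)}$ and $S_\infty$ are odd rational functions of $k$. The functions $S_\infty,Q_1,Q_2,\dots$ are linearly independent modulo the span of the $Q^{(l)}$.
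\end{lem}

\begin{proof}
(a) Clearly $Q_n$ is odd. So is $S_{ln}$, because $C_{ab}(-k)=C_{-b,-a}(k)$ and $\mathcal P_{ln}$ is invariant under $(a,b)\mapsto(-b,-a)$.

A linear relation among these functions holds also for complex $(j,q)$. Fix $(a,b)\in\mathcal P_{ln}$. This pair belongs to no other set $\mathcal P_{l'n'}$, and $(b,a)$ belongs to none. Multiply the relation by $\nu_a\nu_b$ and evaluate at
\[
j=-\tfrac12(a+b),\qquad q=\tfrac{\ii}2(a-b).
\]
At this point $\nu_c=(c-a)(c-b)$ for every $c$, so only the term containing $C_{ab}$ survives. It does not vanish, since
\[
2k^0\cdot k^a=a(b-a),\qquad 2k^0\cdot k^b=b(a-b),\qquad 2k^a\cdot k^b=-(a-b)^2 .
\]
Hence no $S_{ln}$ occurs in the relation. The poles on $\nu_n=0$ then show that no $Q_n$ occurs.

(b) The first expansion follows from $\nu_n\nu_{-n}=(n^2+\nu_0)^2-4j^2n^2$, and each $\nu_0Q^{(l)}$ is a polynomial. For $n\ge2$ the set $\mathcal P_{1n}$ consists of
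\[
(-1,n),\ (-1,-n-1),\ (-n,1),\ (n+1,1),\ (-n,-n-1),\ (n+1,n).
\]
For the last two pairs $C_{ab}=j^2/\nu_0+O(1/n)$. For fixed $a$ and large $|b|$,
\[
C_{ab}=C_{ba}=\frac{k^0\cdot k^a}{\nu_0\nu_a}\Big(j(j+a)+\frac{q^2(2j+a)}b\Big)+O(b^{-2}).
\]
Adding the six terms gives the second expansion, with
\[
S_\infty=\frac{q^3}{\nu_0}\Big(2j^2+\sum_{a=\pm1}\frac{k^0\cdot k^a}{\nu_a}\big(2aq^2(2j+a)-j(j+a)\big)\Big).
\]
In a relation modulo the $Q^{(l)}$, the poles on $\nu_n=0$ exclude the $Q_n$ with $n\ge2$. On the line $q=\ii(j+1)$, where $\nu_1=0$, we have
\[
\nu_0\nu_1Q_1=q^4,\qquad \nu_0\nu_1S_\infty=q^3(j+1)^2(4j^2+7j+2).
\]
These two functions are not proportional, which excludes $Q_1$ and $S_\infty$.
\end{proof}

The intensities of the auxiliary waves are positive numbers. The next lemma shows that this is no restriction.

\begin{lem}\label{Cone}
Let $f_1,\dots,f_d$ be linearly independent odd rational functions whose denominators are products of the $\nu_a$. Then every vector of $\R^d$ is a finite sum $\sum_{i\ge1}\beta_i\,(f_1,\dots,f_d)(k_i)$ with $\beta_i\ge0$.
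\end{lem}

\begin{proof}
Otherwise the convex cone of these sums lies in a closed half space. Then a nonzero linear combination $f$ of the $f_l$ satisfies $f(k_i)\ge0$ for all $i\ge1$. Multiplying by factors $\nu_a\nu_{-a}$, which are even in $k$ and nonnegative, we may assume that $f$ is an odd polynomial. By Lemma \ref{Lat}(a), its homogeneous part of highest degree is nonnegative on $\R^2$. Being odd, that part vanishes, which is a contradiction.
\end{proof}

\section{The Resonant System}\label{Res}

From now on we keep $k_0$ and finitely many of the other vectors, renumbered as $k_1,\dots,k_r$. Call $m\in\Z^{r+1}$ \emph{resonant} if it has exactly one nonzero entry. If $m$ has two or more nonzero entries, then $\omega(m)^2$ is irrational, and so
\[
d(m):=|k(m)|^2-\omega(m)^2\ne0 .
\]
To each resonant $m=n\e_i$ we attach a variable $z_m=z_{i,n}$, with $z_{-m}=\bar z_m$. The variables with a given $i$ form the \emph{family} $i$. The \emph{index} of a monomial $z_{m^1}\cdots z_{m^p}$ is $m^1+\dots+m^p$.

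Put $\theta_m=k(m)\cdot y-\omega(m)t$. We look for a formal solution of \eqref{S} of the form
\begin{equation}\label{NF}
\phi=\sum_{m\ \rm resonant}z_me^{\ii\theta_m}
+\sum_{\substack{m\ \rm nonresonant\\ k(m)\ne0}}\Phi_m(z)e^{\ii\theta_m},\qquad
\dot z_m=Z_m(z).
\end{equation}
Here $\Phi_m$ and $Z_m$ are formal power series whose monomials have index $m$ and degree at least two. Substitute \eqref{NF} in \eqref{S} and compare the coefficients of a monomial. This expresses its coefficient in $d(m)\Phi_m$, or in $-2\ii\omega(m)Z_m$ if $m$ is resonant, through finitely many coefficients of lower degree. Hence $\Phi$ and $Z$ exist and are unique. By (P3) and induction,
\begin{equation}\label{Real}
\text{the coefficients of $\Phi$ are real and those of $Z$ are imaginary.}
\end{equation}
We write $Z^{(p)}$ for the part of $Z$ of degree $p$.

The family $0$ describes a plane wave $Y=(0,f(x))$, where $x=y_1-t$. Its strain $\gamma=f'$ has the Fourier coefficients $\gamma_n=-|n|z_{0,n}$. Put
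\[
\mu_2(k)=\sum_{n\ge1}Q_n(k)|\gamma_n|^2,\qquad
\mu_3(k)=2\operatorname{Re}\sum_{1\le l\le n}S_{ln}(k)\gamma_l\gamma_n\bar\gamma_{l+n},
\]
and, for $i\ge1$, let $\lambda_i=|k_i|-k_i\cdot k_0>0$.

\begin{lem}\label{Coef}
{\rm(a)} No monomial of $\Phi$ or $Z$ involves only one family.

{\rm(b)} Let $i\ne i'$ and $n\ge1$. The terms of $Z_{i,n}$ which are linear in the family $i$, and otherwise involve only the family $i'$, add up to $-\ii\Lambda z_{i,n}$, where $\Lambda$ is a real-valued formal series. If $i'=0$, then
\[
\Lambda=-\lambda_i|k_i|^{-1}\mu_2(nk_i)+O(\gamma^3).
\]

{\rm(c)} Let $i,n\ge1$. The terms of $\dot\gamma_n$ which are products of $|z_{i,1}|^2$ and variables of the family $0$ add up to
\[
\ii n\lambda_i|z_{i,1}|^2\Big(\frac{\partial}{\partial\bar\gamma_n}\big(\mu_2(k_i)+\mu_3(k_i)\big)+O(\gamma^3)\Big).
\]
\end{lem}

\begin{proof}
Part (a) follows from (P2) and uniqueness.

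For (b) let first $i'=0$, and write $k=nk_i=(j,q)$. Consider the terms of the formal solution $(Y,p)$ which are products of $z_{i,n}$ and variables of the family $0$. By (a), they give a formal solution of the linearization of \eqref{E} at the plane wave. It has the form $(\xi(x),\pi(x))e^{\ii(qy_2-\lambda t)}$, with $\lambda=|k|-j+\Lambda$. On such functions $\Box=2\ii\lambda\partial_x+q^2-\lambda^2$. So the linearized system is
\begin{equation}\label{Lin}
2\lambda(-\ii\partial_x-\mu)\xi=\nabla_\gamma\pi,\qquad \nabla_\gamma\cdot\xi=0,
\end{equation}
where
\[
\nabla_\gamma=(\partial_x-\ii q\gamma,\ \ii q),\qquad \mu=\frac{q^2-\lambda^2}{2\lambda}.
\]
The second equation in \eqref{Lin} says that $e^{-\ii qf}\xi$ is a combination of the orthonormal fields $e^{\ii(j+a)x}(k^a)^\perp/|k^a|$, $a\in\Z$. Multiply the first equation by $e^{-\ii qf}$ and project on these fields. The pressure drops out, and $\mu$ is an eigenvalue of the Hermitian matrix
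\begin{equation}\label{Mat}
(j+a)\delta_{ab}+q\gamma_{a-b}\frac{k^a\cdot k^b}{|k^a||k^b|}\qquad(a,b\in\Z).
\end{equation}
At $\gamma=0$ it is the simple eigenvalue $j$. Since $\gamma_0=0$, the usual perturbation series gives
\[
\mu=j-q^2\sum_{a\ne0}\frac{(k^0\cdot k^a)^2}{a\nu_0\nu_a}|\gamma_a|^2
+q^3\sum_{a,b\ne0}\frac{C_{ab}}{ab}\gamma_{-a}\gamma_{a-b}\gamma_b+O(\gamma^4).
\]
As $(k^0\cdot k^a)^2=\nu_0\nu_a-a^2q^2$, this is $j+\mu_2(k)+\mu_3(k)+O(\gamma^4)$. The whole series $\mu$ is real, and hence so is $\lambda=\sqrt{\mu^2+q^2}-\mu$. This proves (b) for $i'=0$. The computation did not use that $j$ and $q$ are integers. So the case $i'\ne0$ follows after a rotation and a dilation.

For (c) take $k=k_i$. The second component of \eqref{E} is
\[
\Box Y^2=\partial_1(p\,\partial_2Y^1)-\partial_2(p+p\,\partial_1Y^1).
\]
Collect the products of $|z_{i,1}|^2$ and variables of the family $0$. They do not depend on $y_2$. The part of $Y^2$ with indices in $\Z\e_0$ is exactly $f$, because $Y-R\phi$ is a gradient. By (a) and (b), $\ddot f$ contains no term of the kind collected. Therefore these terms satisfy
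\[
-2\dot\gamma=2q|z_{i,1}|^2\,\partial_x\operatorname{Im}(\pi\bar\xi^1).
\]
Multiplying the first equation of \eqref{Lin} by $\bar\xi$ and taking imaginary parts, we get $\partial_x\operatorname{Im}(\pi\bar\xi^1)=-\lambda\partial_x|\xi|^2$. On the other hand, the first variation of the eigenvalue of \eqref{Mat} is $\delta\mu=q\|\xi\|_{L^2}^{-2}\int|\xi|^2\delta\gamma$. Hence
\[
\dot\gamma_n=\ii n\lambda\|\xi\|_{L^2}^2|z_{i,1}|^2\frac{\partial\mu}{\partial\bar\gamma_n}.
\]
The series $\lambda\|\xi\|_{L^2}^2$ contains only monomials of index zero, so it equals $\lambda_i+O(\gamma^2)$. This proves (c).
\end{proof}

In a monomial of index $n\e_i$, the factors from any other family have total index zero. Lemma \ref{Coef} therefore gives
\begin{equation}\label{Z3}
Z^{(2)}=0,\qquad Z^{(3)}_m(z)=-\ii\Omega_m(z)z_m ,
\end{equation}
where $\Omega_m$ is a real linear combination of the $|z_{m'}|^2$ of the other families.

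\section{Approximate Solutions}\label{App}

Given weights $\beta_1,\dots,\beta_r>0$, write
\[
\widehat Q_n=\sum_i\beta_iQ_n(k_i),\qquad \widehat S_{ln}=\sum_i\beta_iS_{ln}(k_i).
\]
In this section and the next we assume that
\begin{equation}\label{Tune}
\widehat Q_n=0\quad(1\le n\le M),\qquad \widehat Q_n=1\quad(M<n\le n_*).
\end{equation}
Put $z=A\zeta$. We call
\[
u=(\zeta_{0,1},\dots,\zeta_{0,M},\zeta_{1,1},\dots,\zeta_{r,1})
\]
and their conjugates the \emph{active} variables, and the remaining variables \emph{passive}. Let $\mathcal K$ be the compact set
\[
\sum_{n=1}^Mn^2|u_{0,n}|^2=1,\qquad \lambda_i|u_{i,1}|^2=\eta^2\beta_i\quad(1\le i\le r).
\]

We claim that if $\eta$ is small, then on $\mathcal K$ the passive variables do not resonate with the active ones under the flow of $Z^{(3)}$. By Lemma \ref{Coef}(c) and \eqref{Tune},
\begin{equation}\label{Div0}
\Omega_{0,n}(u)=0\quad(n\le M),\qquad \Omega_{0,n}(u)=-\eta^2n\ne0\quad(M<n\le n_*).
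\end{equation}
For $i\ge1$ and $2\le n\le n_*$, Lemma \ref{Coef}(b) gives
\[
\Omega_{i,n}(u)-n\Omega_{i,1}(u)
=\frac{\lambda_i}{|k_i|}\sum_{l=1}^M\big(nQ_l(k_i)-Q_l(nk_i)\big)l^2|u_{0,l}|^2+O(\eta^2).
\]
Both coordinates of $k_i$ are nonzero, so the $Q_l(k_i)$ are nonzero and have the same sign. Since $|k_i|\ge10M$, formula \eqref{QS} gives $0<Q_l(nk_i)/Q_l(k_i)<3/n<n$. Thus, for small $\eta$,
\begin{equation}\label{Divi}
\Omega_{i,n}(u)-n\Omega_{i,1}(u)\ne0\quad\text{on }\mathcal K\qquad(2\le n\le n_*).
\end{equation}
We fix such an $\eta$.

We now express the passive variables through the active ones. Set
\[
\zeta(u)=u+\sum_{p=1}^{100}A^pv_p(u),\qquad
V(\zeta)=\sum_{p=0}^{100}A^pZ^{(p+3)}(\zeta),
\]
where the $v_p$ have only passive components. Let $G(u)$ be the active part of $V(\zeta(u))$.

\begin{lem}\label{Slave}
On a neighborhood $\mathcal O$ of $\mathcal K$ one can choose the $v_p$ so that
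\begin{equation}\label{Inv}
D\zeta(u)\,G(u)=V(\zeta(u))+O(A^{101}).
\end{equation}
The component $v_{p,m}$ vanishes unless $|m|\le n_*$. It is a finite sum of monomials in $u,\bar u$ of index $m$, multiplied by smooth real functions of the squared moduli of the active variables.
\end{lem}

\begin{proof}
We use induction on $p$. By \eqref{Z3}, the coefficient of $A^p$ in a passive component of \eqref{Inv} is an equation
\[
Dv_{p,m}\,Z^{(3)}(u)+\ii\Omega_m(u)v_{p,m}=\ii h_{p,m},
\]
where $h_{p,m}$ is determined by $v_1,\dots,v_{p-1}$. By \eqref{Real} it has the form stated in the lemma. It vanishes unless $|m|\le(p+3)!\,M$.

The flow of $Z^{(3)}$ preserves the moduli and rotates each monomial. So the operator on the left multiplies each term by $\ii$ times a real function of the moduli. On $\mathcal K$ this function is $\Omega_{0,n}$ if $m=n\e_0$, and $\Omega_{i,n}-n\Omega_{i,1}$ if $m=n\e_i$ with $i\ge1$. By \eqref{Div0} and \eqref{Divi} we can divide by it near $\mathcal K$.
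\end{proof}

Let $u(t)$ solve the finite system
\begin{equation}\label{Red}
\dot u=A^2G(u),\qquad u(0)\in\mathcal K .
\end{equation}
We consider it on an interval $[0,T]$ in two cases:
\begin{equation}\label{Cases}
\text{(I)}\quad T=\tau_0\eta^{-2}A^{-3};\qquad\qquad
\text{(II)}\quad M=1,\quad T\le A^{-4}.
\end{equation}

\begin{lem}\label{ODE}
For small $A$ the solution stays in a compact subset of $\mathcal O$ independent of $A$. The linearized flow of \eqref{Red} between any two times in $[0,T]$ has norm $O(A^{-2})$. In case {\rm(I)},
\[
-nu_{0,n}(t)=\Gamma_n(\eta^2A^3t)+O(A),
\]
where $\Gamma$ solves \eqref{3W} with $c_{ln}=\widehat S_{ln}$ and $\Gamma_n(0)=-nu_{0,n}(0)$. In case {\rm(II)} all the moduli are constant, and $u_{0,1}(t)=u_{0,1}(0)+O(A^4t)$.
\end{lem}

\begin{proof}
Let $i\ge1$ and $I_i=|u_{i,1}|^2$. We first show that, on $\mathcal O$ and together with derivatives in $u$,
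\begin{equation}\label{Idot}
\dot I_i=O(A^5).
\end{equation}
Up to $O(A^3)$, $G_{i,1}$ is the component $(i,1)$ of $Z^{(3)}(\zeta)+AZ^{(4)}(\zeta)+A^2Z^{(5)}(u)$. By Lemma \ref{Coef}(b), the terms which are linear in the family $i$ and involve only one other family give an imaginary multiple of $u_{i,1}$. The other monomials of degree four are $|\zeta_{m'}|^2\zeta_{i,n+1}\bar\zeta_{i,n}$. They are $O(A^2)$ if $n\ge2$. For $n=1$ we note that $\zeta_{i,2}$ is a real multiple of $Au_{i,1}^2$, up to $O(A^2)$, because the only active monomials of degree four and index $2\e_i$ are $|u_{m'}|^2u_{i,1}^2$. The other active monomials of degree five are $u_{i,1}$ times two squared moduli. By \eqref{Real}, $G_{i,1}$ is thus an imaginary multiple of $u_{i,1}$, up to $O(A^3)$. This is \eqref{Idot}.

Let $I^*$ be the value of $I$ on $\mathcal K$, and put $\Gamma^A_n=-nu_{0,n}$. By Lemma \ref{Coef}(c) and \eqref{Tune},
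\begin{equation}\label{Gdot}
\dot\Gamma^A_n=\ii nA^2\sum_i\lambda_i(I_i-I_i^*)Q_n(k_i)\Gamma^A_n
+\ii n\eta^2A^3\frac{\partial H}{\partial\bar\Gamma_n}(\Gamma^A)+O(A^4).
\end{equation}
In case (I), \eqref{Idot} gives $I-I^*=O(A^2)$, and Gronwall's inequality gives $\Gamma^A=\Gamma+O(A)$. In particular $u$ stays close to $\mathcal K$. The right hand sides of \eqref{Idot} and \eqref{Gdot} do not depend on the phases of the $u_{i,1}$, since their indices have no entry $i\ge1$. So $(\delta\Gamma^A,A^{-1}\delta I)$ solves a closed linear system with coefficients $O(A^3)$. The variations of the phases are obtained from it by one integration, with coefficients $O(A^2)$. This gives the bound $O(A^{-2})$.

In case (II) each family has one active variable. By Lemma \ref{Slave} and \eqref{Real}, each $G_m$ is then $\ii u_m$ times a real function of the moduli. So the moduli are constant, and the linearized flow is $O(1+A^2T)$. Finally $H=0$, and \eqref{Gdot} gives the last assertion.
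\end{proof}

Let $\Psi_l(t,z)$ be the formal series for the unknown $a$ which corresponds to \eqref{NF}, truncated at degree $l$. Our approximate solution is
\[
U(t,u)=\Psi_{103}(t,A\zeta(u)),\qquad U(t)=U(t,u(t)).
\]
It is a trigonometric polynomial of bounded degree and of size $O(A)$. By (P1), \eqref{NF} and \eqref{Inv},
\begin{equation}\label{Resid}
\partial_tU+A^2D_uU\,G-\cF(U)=O(A^{100}).
\end{equation}
This holds in every Sobolev norm and together with derivatives in $u$, uniformly for $t\in\R$ and for $u$ in compact subsets of $\mathcal O$.

\section{Estimate of the Error}\label{Err}

Let $L(t)=D\cF(U(t))$, and let $\mathcal S(t,t')$ be the real-linear solution operator of $\dot w=Lw$. Let $E(t)$ be the real span of the vectors
\[
e_\alpha(t)=A^{-1}\frac{\partial U}{\partial u_\alpha}(t,u(t)),
\]
where the $u_\alpha$ are the real and imaginary parts of the active variables. Up to $O(A)$, these vectors form an orthogonal real basis of the complex span of the \emph{active modes}, that is, of the $e^{\ii k\cdot y}$ with $k\in\{k_0,2k_0,\dots,Mk_0,k_1,\dots,k_r\}$. Hence $\sigma_U$ is uniformly nondegenerate on $E(t)$, and we can write
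\[
w=\sum_\alpha c_\alpha e_\alpha+w^\perp,\qquad \sigma_U(w^\perp,e_\alpha)=0 .
\]

\begin{lem}\label{Stab}
In both cases of \eqref{Cases}, for $0\le t'\le t\le T$ and small $A$,
\[
\|(\mathcal S(t,t')h)^\perp\|_{L^2}\lesssim\|h\|_{L^2},\qquad
\|\mathcal S(t,t')h\|_{H^3}\lesssim A^{-17}\|h\|_{H^3}.
\]
\end{lem}

\begin{proof}
We may assume that $h$ is smooth. Put $w=\mathcal S(t,t')h$. Norms without a subscript are $L^2$ norms.

\emph{Step 1. Separation of the two components.}
By (P4) and \eqref{Resid}, any two smooth functions $w_1,w_2$ satisfy
\begin{equation}\label{Symp}
\begin{split}
\frac d{dt}\sigma_U(w_1,w_2)={}&\sigma_U(\dot w_1-Lw_1,w_2)+\sigma_U(w_1,\dot w_2-Lw_2)\\
&+O(A^{100}\|w_1\|\|w_2\|).
\end{split}
\end{equation}
Differentiating \eqref{Resid} in $u$ gives
\[
\dot e_\alpha-Le_\alpha=-A^2\sum_{\alpha'}(\partial_\alpha G_{\alpha'})e_{\alpha'}+O(A^{99}).
\]
Consequently
\[
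\dot w^\perp-Lw^\perp=-\sum_\alpha(\dot c-A^2DG\,c)_\alpha e_\alpha+O(A^{99}\|w\|).
\]
Apply \eqref{Symp} to the identity $\sigma_U(w^\perp,e_\alpha)=0$. It shows that the pairing of the left hand side with $e_\alpha$ is $O(A^{99}\|w\|)$. Therefore
\begin{equation}\label{Split}
\dot c=A^2DG\,c+O(A^{99}\|w\|),\qquad \dot w^\perp=Lw^\perp+O(A^{99}\|w\|).
\end{equation}

\emph{Step 2. Removal of the antilinear terms.}
Put $z=A\zeta(u(t))$. Then $\dot z=Z^{(3)}(z)+O(A^4)$. By (P1), up to an operator of norm $O(A^4)$ on $L^2$, the operator $L+\ii|\nabla|$ is a finite sum of terms
\[
w\mapsto z_{m^1}\cdots z_{m^p}\,e^{-\ii\omega(m)t}\,(Kw+K'\bar w),\qquad 1\le p\le3 .
\]
Here $m$ is the index of the monomial, and $K,K'$ are bounded complex-linear operators which shift frequencies by $k(m)$. The antilinear term sends the mode $k$ of $w$ to the mode $k'=k(m)-k$.

Make the substitution
\[
w=\tilde w+z_{m^1}\cdots z_{m^p}\,e^{-\ii\omega(m)t}K''\overline{\tilde w},
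\]
where the entries of $K''$ are those of $K'$ divided by $\ii(|k|+|k'|-\omega(m))$, and are zero when this number vanishes. The divisor tends to infinity with $k$. So $K''$ and $|\nabla|K''+K''|\nabla|$ are bounded. The substitution removes all entries of $K'$ except those satisfying \eqref{Pair}, and it creates only bounded terms of the same form and of higher degree.

Doing this for $p=1,2,3$ in turn, we obtain an operator $\mathcal T(t)=I+O(A)$ such that $w=\mathcal T\tilde w$ transforms $\dot w=Lw$ into
\[
\partial_t\tilde w=L_c\tilde w+L_a\tilde w+O(A^4)\tilde w .
\]
Here $L_c$ is complex-linear. The operator $L_a$ is antilinear and has finitely many entries, all satisfying \eqref{Pair}.

No monomial of $L_a$ involves only one family $i$. Indeed, by (P2) the operators attached to such monomials vanish on the modes parallel to $k_i$, and the substitutions preserve this property. By Lemma \ref{Lat}(b) those are the only modes for which \eqref{Pair} can hold.

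Now let $\tilde w=\mathcal T^{-1}w^\perp$. Its coefficients on the active modes are $O(A\|\tilde w\|)$, by the definition of $w^\perp$. The passive variables are $O(A)$. Hence
\begin{equation}\label{Small}
|\zeta_{i,n}|\,|\tilde w_{nk_i}|\lesssim A\|\tilde w\|\qquad\text{for all }i\ge0,\ n\ge1 .
\end{equation}
By Lemma \ref{Lat}(b), a term of degree two in $L_a$ has a monomial $z_{i,n}z_{i',n'}$ with $n,n'\ge1$, and it couples only the modes $nk_i$ and $n'k_{i'}$. By \eqref{Small} it contributes $O(A^3\|\tilde w\|)$ to $L_a\tilde w$, and $O(A^4\|\tilde w\|^2)$ to $\langle\tilde w,L_a\tilde w\rangle$. The terms of degree three have size $O(A^3)$.

If $M=1$, the terms of degree three also contribute only $O(A^4\|\tilde w\|^2)$ to this scalar product. This is clear if the monomial has a passive factor. Otherwise it is an active monomial of degree three which involves at least two families. By Lemma \ref{Lat}(b) its index must be $2\e_i+\e_{i'}$ with $i\ne i'$, and then one of the two coupled modes is active.

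Put $\kappa=A^3$ in case (I) and $\kappa=A^4$ in case (II), so that $\kappa T\lesssim1$. We have shown that
\begin{equation}\label{La}
\|L_a\tilde w\|\lesssim A^3\|\tilde w\|,\qquad
|\langle\tilde w,L_a\tilde w\rangle|\lesssim\kappa\|\tilde w\|^2 .
\end{equation}

\emph{Step 3. The wave action.}
Define
\[
\mathcal A=\sigma_U\big(\mathcal T\tilde w,\mathcal T(\ii\tilde w)\big)=(1+O(A))\|w^\perp\|^2 .
\]
Since $L_c$ commutes with multiplication by $\ii$, \eqref{Split} gives
\[
(\partial_t-L)\mathcal T(\ii\tilde w)=2\mathcal T(\ii L_a\tilde w)+O(A^4\|\tilde w\|+A^{99}\|w\|).
\]
Also $\sigma_U(\mathcal T\cdot,\mathcal T\cdot)=\sigma_0+O(A)$. So \eqref{Symp} and \eqref{La} imply
\[
|\dot{\mathcal A}|\lesssim\kappa\mathcal A+A^{99}\|w\|\mathcal A^{1/2}.
\]
By Gronwall's inequality, \eqref{Split} and Lemma \ref{ODE},
\[
\|w^\perp\|+A^2|c|\lesssim\|h\|+A^{95}\sup\|w\| .
\]
For small $A$ it follows that $\|w\|\lesssim A^{-2}\|h\|$ and $\|w^\perp\|\lesssim\|h\|$.

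Finally we commute the equation with derivatives in $y$. By (P1) and the bound just proved, for $j=1,2,3$,
\[
\sup\|w\|_{H^j}\lesssim A^{-2}\big(\|h\|_{H^j}+AT\sup\|w\|_{H^{j-1}}\big).
\]
Since $T\le A^{-4}$, this gives $\|w\|_{H^j}\lesssim A^{-2-5j}\|h\|_{H^j}$.
\end{proof}

\begin{lem}\label{NL}
Let $0\le t'\le T$, and let $h$ be smooth with $\|h\|_{H^3}\le A^{59}$. For small $A$, the solution of \eqref{A} with $a(t')=U(t')+h$ is smooth on $[t',T]$, and
\[
\|a(t)-U(t)-\mathcal S(t,t')h\|_{H^3}\lesssim A^{63}.
\]
\end{lem}

\begin{proof}
By (P1) and \eqref{Resid}, $w=a-U$ satisfies $\dot w=Lw+O(A^{100}+\|w\|_{H^3}^2)$ in $H^3$. By Lemma \ref{Stab}, $\|\mathcal S(t,t')h\|_{H^3}\le CA^{42}$. As long as $\|w\|_{H^3}\le2CA^{42}$, the integral in Duhamel's formula is $O(A^{-17}A^{-4}A^{84})=O(A^{63})$. A continuity argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
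By Lemmas \ref{Ind}(a) and \ref{Cone}, we can choose finitely many $k_i$ and weights $\beta_i>0$ such that \eqref{Tune} holds and $\widehat S_{ln}=c_{ln}$ for $l+n\le M$. Take $u(0)\in\mathcal K$ with $-nu_{0,n}(0)=\Gamma_n(0)$, and apply Lemma \ref{NL} in case (I), with $t'=0$ and $h=0$.

In any fixed Sobolev norm, the variables $u_{i,1}$ with $i\ge1$ contribute at most $C\eta A$ to $U$, where $C$ does not depend on $\eta$. The passive variables and the nonlinear terms of $\Psi_{103}$ contribute $O(A^2)$, and $Y-R\phi$ is quadratic in $\phi$. By Lemma \ref{ODE}, the variables $u_{0,n}$ give $DY_*$ up to $O(A^2)$. Finally $a-U$ vanishes at $t=0$ and is $O(A^{63})$ in $H^3$. We choose first $\eta$ and then $A$ small.
\end{proof}

\section{Instability in the Smooth Topology}\label{Inst}

In this section we prove Theorem \ref{T2}. We take $M=1$, so that the moduli of the active variables do not change. We shall show that the linearized flow carries waves from a frequency $n_0$ to a much larger frequency $K$. Put
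\[
K=A^{-c},\qquad n_0=\lceil A^{-c_0}\rceil,\qquad
c_0=\min\Big(\frac c2,\frac1{s+4}\Big),\qquad T=K^2\eta^{-2}A^{-3},
\]
where $0<c<1/4$ is an absolute constant to be chosen. For small $A$ we are in case (II) of \eqref{Cases}.

Fix an integer $p\ge1+1/c_0$. Apply Lemma \ref{Cone} to $S_\infty,Q_1,\dots,Q_{n_*}$ and a basis of the span of $Q^{(1)},\dots,Q^{(p)}$. These functions are independent by Lemma \ref{Ind}(b). We obtain vectors and weights such that \eqref{Tune} holds and, as $n\to\infty$,
\begin{equation}\label{Tail}
\widehat Q_n=O(n^{-2p}),\qquad s_n:=\widehat S_{1n}=n^{-2}+O(n^{-3}).
\end{equation}
We take $u(0)\in\mathcal K$ with $u_{0,1}(0)=\ii$, and put $z=A\zeta(u(t))$.

\medskip
\emph{Step 1. The equation for high harmonics.}
Let $g_n(t)$ be a variation of the strain coefficients $\gamma_n$, supported in $n_0\le n\le2K$. Let $\delta z$ be the corresponding variation of $z$, and set
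\[
W=D_z\Psi_4(t,z)\,\delta z,\qquad |g|_*^2=\sum_n\frac{|g_n|^2}n .
\]
If $m$ has at most four nonzero entries, then $d(m)$ is an algebraic integer of degree at most $16$ whose conjugates are $O(|m|^2)$. So $|d(m)|\gtrsim|m|^{-30}$ when $d(m)\ne0$. With (P3), this shows that the coefficients of degree at most four in \eqref{NF} grow at most like an absolute power of the indices. Below, $C_1$ denotes a sufficiently large absolute constant.

It follows first that
\begin{equation}\label{W0}
W=-2\sum_nn^{-1/2}g_ne^{\ii n(y_1-t)}+O(AK^{C_1}|g|_*)\quad\text{in }L^2 .
\end{equation}
Next, $\Psi_4$ and $Z^{(3)}+Z^{(4)}$ satisfy the equation \eqref{A} up to terms of degree five in $z$. Differentiate this identity in the direction $\delta z$, and use $U=\Psi_4+O(A^5)$ and $\dot z=Z^{(3)}+Z^{(4)}+O(A^5)$. We get
\begin{equation}\label{W1}
\dot W-LW=D_z\Psi_4\big(\delta\dot z-D(Z^{(3)}+Z^{(4)})(z)\delta z\big)+O(A^4K^{C_1}|g|_*).
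\end{equation}

For small $A$ we have $n_0>3n_*$, so the bracket in \eqref{W1} has components only in the family $0$. The terms containing a passive variable of $z$ can be included in the error. The others are given by Lemma \ref{Coef}(c). By Lemma \ref{ODE} we have $\gamma_1=-\ii A+O(A^2K^2)$, and the second term can also be included in the error. In terms of the strain and of the time $\tau=\eta^2A^3t$, the bracket is then $\eta^2A^3$ times
\begin{equation}\label{rn}
r_n=\frac{dg_n}{d\tau}-n(s_{n-1}g_{n-1}-s_ng_{n+1})-\ii A^{-1}n\widehat Q_ng_n .
\end{equation}

\medskip
\emph{Step 2. A wave which travels to high frequency.}
For large $n$ put $\ell_n=-\log s_n$. Since $s_n$ is a rational function of $n$, \eqref{Tail} gives $\ell_{n+1}-\ell_n=2/n+O(n^{-2})$. Define $\rho_n>0$ by
\[
2\log\rho_n=\ell_n-\sum_{j\ge0}(-1)^j(\ell_{n+j+1}-\ell_{n+j}).
\]
Then $s_n\rho_n\rho_{n+1}=1$ and $\rho_n=n+O(1)$.

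Let $\chi$ be a smooth function which equals $0$ on $(-\infty,0]$ and $1$ on $[\frac12,\infty)$. For $0\le\tau\le K^2$ put
\[
\chi_n=\chi\Big(\frac{\tau-n^2/4}{K^2}\Big),\qquad
g_n=\rho_n\chi_n\quad(n\ge n_0),\qquad g_n=0\quad(n<n_0).
\]
Then $g$ is supported in $n_0\le n\le2K$, it vanishes at $\tau=0$, and $|g|_*\lesssim K$. At $\tau=K^2$ we have $g_n=\rho_n$ for $K/2\le n\le K$.

By \eqref{Tail} and the choice of $p$, the last term of \eqref{rn} is $O(A^{-1}n_0^{2-2p})=O(A)$, and hence $O(K^{-2})$. For $n>n_0$ the other terms of \eqref{rn} equal
\[
\frac n{\rho_n}\Big(\frac{\rho_n^2}n\frac{d\chi_n}{d\tau}-\chi_{n-1}+\chi_{n+1}\Big).
\]
This is $O(K^{-2})$ by Taylor's formula, since $\rho_n^2/n=n+O(1)$, and it vanishes for $n>2K+1$. For $n=n_0-1$ and $n=n_0$ we have $r_n=O(1)$.

Now fix $c$ so small that $AK^{C_1+3}\le1$. Then \eqref{W0} and \eqref{W1} give
\[
\dot W-LW=A^3h(t)+h_1(t),\qquad W(0)=0,
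\]
where $h(t)$ has frequencies $O(n_0)$ and
\[
\|h(t)\|_{L^2}\lesssim1,\qquad \int_0^T\|h_1(t)\|_{L^2}\,dt\lesssim\sqrt{\log K}.
\]

Let $\Pi$ be the projection on the frequencies $|k|\ge K/2$. By \eqref{W0}, $\|\Pi W(T)\|_{L^2}\gtrsim K$. The space $E(T)$ consists of trigonometric polynomials of bounded degree, so $\Pi$ annihilates it. Lemma \ref{Stab} therefore shows that $\Pi\mathcal S(T,t)$ is uniformly bounded on $L^2$. By Duhamel's formula,
\[
K\lesssim K^2\sup_{0\le t\le T}\|\Pi\mathcal S(T,t)h(t)\|_{L^2}+\sqrt{\log K}.
\]
Hence there is a time $t'<T$ such that $h=h(t')$ satisfies
\begin{equation}\label{Gain}
\|\Pi\mathcal S(T,t')h\|_{L^2}\gtrsim K^{-1}.
\end{equation}

\medskip
\emph{Step 3. The nonlinear solution.}
Let $a$ solve \eqref{A} with $a(t')=U(t')+A^{60}h$. We have
\[
\|A^{60}h\|_{H^{s+3}}\lesssim A^{60}n_0^{s+3}=o(A^{59}).
\]
So $\|DY(t')\|_{H^s}\lesssim A$, and Lemma \ref{NL} applies. The solution is smooth on $[t',T]$ and $|DY|\lesssim A$ there. Since $\Pi U=0$, Lemma \ref{NL} and \eqref{Gain} give $\|\Pi a(T)\|_{L^2}\gtrsim A^{61}$. With the absolute constant $s_0=62/c$ we conclude that
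\[
\|DY(T)\|_{H^{s_0}}\gtrsim\|a(T)\|_{H^{s_0}}\gtrsim A^{61}K^{s_0}=A^{-1}.
\]
Translating $t'$ to $0$ and taking $A$ small proves Theorem \ref{T2}. \qed

\end{document}
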